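\documentclass[letterpaper,reqno,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{conjW}{Conjecture $\mathrm{W}_d$}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cl}{Claim}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pP}{\mathbb{P}}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\labelenumi}{\rm{(\theenumi)}}
\numberwithin{equation}{section}

\title[The density of non-Wieferich primes]{Alternating products modulo $p$ and the density of non-Wieferich primes}
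\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Wieferich primes, Fermat quotients, interpolation determinants}
\subjclass[2020]{11A07, 11A41, 11J72}

\begin{document}

\begin{abstract}
A Wieferich prime is a prime $p$ with $2^{p-1}\equiv 1 \pmod{p^2}$.
We prove unconditionally that the non-Wieferich primes have lower natural density greater than $2/5$ and lower logarithmic density greater than $4/7$.
The same estimate shows that the Fermat quotients $(2^{p-1}-1)/p$ satisfy no fixed quadratic congruence modulo almost all primes $p$.
\end{abstract}

\maketitle

\section*{Introduction}
For an odd prime $p$, let $q_p=(2^{p-1}-1)/p$ be the Fermat quotient of $2$.
The prime $p$ is called a Wieferich prime if it divides $q_p$.
These primes arose in Wieferich's work on Fermat's equation \cite{Wi}, and only two of them, $1093$ and $3511$, have been found.
They are expected to have density zero, but for a long time even the infinitude of the non-Wieferich primes was known only conditionally: Silverman \cite{Si} deduced it from the $abc$ conjecture.
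Following work of Matsusaka \cite{Ma} on finite zeta values, Bachmann \cite{Ba} recently proved it unconditionally.
Ogarko \cite{Og} then showed, with the help of computer-verified certificates, that more than one third of the primes are non-Wieferich.

The question is the first case of a transcendence problem.
The residues of the $q_p$ define an element $\log_{\cA}(2)$ of the $\Q$-algebra $\cA=\prod_p\F_p/\bigoplus_p\F_p$, and this element is expected to satisfy no polynomial equation over $\Q$ (see \cite{MS} for problems of this kind).
For $f\in\Z[X]$, put
\[
W_f=\{\,p \text{ an odd prime}\mid f(q_p)\equiv 0 \ (\mathrm{mod}\ p)\,\},
\]
so that $f=X$ gives the Wieferich primes. The expectation can be stated one degree at a time.

\begin{conjW}
If $f\in\Z[X]$ is nonzero of degree at most $d$, then infinitely many primes lie outside $W_f$.
\end{conjW}

The case $d=1$ is the subject of \cite{MS} and \cite{Ba}. Here we settle the case $d=2$, and we raise the proportion one third to two fifths.

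We work with the rational function
\[
F_p(t)=\pm\prod_{p/3<a<2p/3}(t+a)^{(-1)^a}\ \in\ \F_p(t).
\]
Its degree is only about $p/6$. It satisfies the equation $F_p(t)F_p(t+1)=(3t+1)/(3t+2)$, in which $p$ does not appear, and its first three Taylor coefficients at $0$ are $1$, $2q_p$ and $2q_p^2$.
Consequently, there is a single rational interpolation problem over $\Q$, with triple nodes at $-n,\dots,n$, which has a solution of abnormally small degree modulo every Wieferich prime in a long range.
A nonzero determinant attached to the problem is therefore divisible by high powers of these primes, and the product formula limits their number.

\begin{mainthm}[\textup{=Theorem \ref{main result}}]
Let $f\in\Z[X]$ have degree $d\ge1$.
\begin{enumerate}
\item The upper logarithmic density of $W_f$ is at most $0.426\,d$.
\item If $d=1$, then the upper natural density of $W_f$ is at most $0.592$.
\end{enumerate}
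In particular, the non-Wieferich primes have lower logarithmic density greater than $4/7$ and lower natural density greater than $2/5$, and Conjecture $\mathrm{W}_2$ is true.
\end{mainthm}

The proof needs no machine computation.
Because the constant in (1) is below $1/2$, we also obtain non-Wieferich primes with prescribed splitting in any quadratic field (Corollary \ref{quadratic fields}).
We do not prove that the Wieferich primes have density zero, and we obtain nothing on Conjecture $\mathrm{W}_d$ for $d\ge3$.

Several ingredients come from earlier work.
Playing divisibility by many primes against growth is familiar from the study of congruence-preserving sequences \cite{Ru}, and it entered the present subject through \cite{Ma} and \cite{Ba}.
Determinants are used for such questions in \cite{Tu}, and interpolation determinants in transcendence theory are due to Laurent \cite{La}.
The short harmonic sum for $q_p$ underlying $F_p$ is classical (see \cite{Le}).
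Our comparison with \cite{Og} concerns its main bound. That paper appears to treat logarithmic density as well, and we have not compared that estimate, or its auxiliary functions, with ours.

\section{Preliminaries}
This section fixes notation and records two estimates for determinants. For a real number $x$ we write $x^+=\max(x,0)$ and $x^-=\max(-x,0)$.

\subsection{Densities and absolute values}
For a set $S$ of primes, put $\theta_S(Y)=\sum_{p\in S,\,p\le Y}\log p$.
The \textit{upper natural density} and the \textit{upper logarithmic density} of $S$ are
\[
\limsup_{Y\to\infty}\frac{\#\{p\in S\mid p\le Y\}}{\pi(Y)}
\qquad\text{and}\qquad
\limsup_{Y\to\infty}\frac1{\log Y}\sum_{p\in S,\ p\le Y}\frac{\log p}{p},
\]
and the lower densities are defined with $\liminf$.
Discarding the primes below $Y^{1-\varepsilon}$ shows that the upper natural density is at most $\limsup\theta_S(Y)/Y$.
By the prime number theorem, every bounded, piecewise continuous, compactly supported function $g$ on $[0,\infty)$ satisfies
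\begin{equation}\label{PNT}
\sum_p g(p/n)\log p=\Bigl(\int_0^\infty g(x)\,dx+o(1)\Bigr)n\qquad(n\to\infty).
\end{equation}

For a place $v$ of a number field $K$, we normalize $|\cdot|_v$ so that it extends the usual or the $p$-adic absolute value of $\Q$, and we put $d_v=[K_v:\Q_v]/[K:\Q]$.
The $d_v$ above a given place of $\Q$ add up to $1$, and the product formula reads $\sum_v d_v\log|z|_v=0$ for $z\in K^\times$.

\subsection{Vandermonde determinants}
For a finite subset $S$ of a field, $V(S)$ denotes its Vandermonde determinant, which is defined up to sign.

\begin{lem}\label{Cauchy}
Let $T$ be a set of $M$ points of $\C$ or $\C_p$ whose mutual distances lie in $[B^{-1},B]$, where $B\ge M$.
If $T$ is the disjoint union of two sets $S$ and $S'$ whose cardinalities differ by at most $3$, then
\[
|V(S)V(S')|\le |V(T)|^{1/2}B^{O(M)},
\]
with an absolute implied constant.
\end{lem}
\begin{proof}
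Deleting at most three points changes each side by a factor $B^{O(M)}$, so we may assume that $\#S=\#S'$.
Cauchy's determinant formula then gives
\[
\bigl(V(S)V(S')\bigr)^2=\pm V(T)\det\Bigl(\frac1{s-s'}\Bigr)_{s\in S,\,s'\in S'},
\]
and the last determinant has absolute value at most $M!\,B^M$.
\end{proof}

\begin{lem}\label{Schur}
Let $I$ be a $k$-element subset of $\{0,\dots,k+2\}$. Then
\[
\det(t_i^a)_{1\le i\le k,\ a\in I}=\pm\,\sigma(t_1,\dots,t_k)\prod_{i<i'}(t_{i'}-t_i),
\]
where $\sigma$ is a sum of at most $8^k$ monomials with coefficient $1$, each of total degree at most $3k$.
\end{lem}
\begin{proof}
The quotient $\sigma$ is the Schur polynomial of a partition with at most three columns.
It is a sum of monomials indexed by semistandard tableaux, and each column of such a tableau is determined by a subset of $\{1,\dots,k\}$.
\end{proof}

\section{The alternating product}
We now study the function $F_p$ and the interpolation problem in characteristic zero that imitates it. Put
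\[
R(t)=\frac{3t+1}{3t+2}.
\]

\begin{defn}
For a prime $p\ge5$, let
\[
A_p(t)=\prod_{\substack{p/3<a<2p/3\\ a\text{ even}}}(t+a)\in\Z[t],
\qquad
F_p(t)=\frac{A_p(t)}{A_p(-t)}\in\F_p(t).
\]
The polynomial $A_p$ is monic of degree $p/6+O(1)$.
\end{defn}

\begin{prop}\label{basic}
Let $p\ge5$ be a prime.
\begin{enumerate}
\item $F_p(t)F_p(t+1)=R(t)$ in $\F_p(t)$.
\item $F_p(x)\equiv1+2q_px+2q_p^2x^2 \pmod{x^3}$ in $\F_p[[x]]$.
\end{enumerate}
\end{prop}
\begin{proof}
The involution $a\mapsto p-a$ preserves the interval $(p/3,2p/3)$ and reverses parity. Hence
\begin{equation}\label{alternating}
F_p(t)=\pm\prod_{p/3<a<2p/3}(t+a)^{(-1)^a}.
\end{equation}

(1) Let $a_0$ be the least integer above $p/3$. By \eqref{alternating}, the product telescopes to
\[
F_p(t)F_p(t+1)=\Bigl(\frac{t+a_0}{t+1-a_0}\Bigr)^{(-1)^{a_0}}.
\]
If $p\equiv1\pmod 6$, then $a_0=(p+2)/3$ is odd and equals $2/3$ in $\F_p$.
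If $p\equiv5\pmod 6$, then $a_0=(p+1)/3$ is even and equals $1/3$ in $\F_p$.
In both cases we get $R(t)$.

(2) We have $F_p(0)=1$ and $F_p(x)F_p(-x)=1$, so $F_p(x)\equiv1+sx+s^2x^2/2 \pmod{x^3}$ with $s=F_p'(0)$.
By \eqref{alternating}, $s=\sum_{p/3<a<2p/3}(-1)^a/a$. Put $u=\sum_{0<a<p/3}(-1)^a/a$. Then
\[
u+s=\sum_{0<a<p/3}\frac1a-\sum_{0<a<2p/3}\frac1a=-\sum_{p/3<a<2p/3}\frac1a=0
\]
in $\F_p$. The binomial expansion of $(1+1)^p$ gives $\sum_{0<a<p}(-1)^a/a=-2q_p$.
The summand is invariant under $a\mapsto p-a$, so $2u+s=-2q_p$. Therefore $s=2q_p$.
\end{proof}

\begin{eg}
For $p=7$ we have $F_7(t)=(4+t)/(4-t)$. Thus $F_7(t)F_7(t+1)=(t+5)/(t+3)=R(t)$ and $F_7'(0)=4=2q_7$ in $\F_7$.
\end{eg}

Define $\Pi_j\in\Q(x)$ for $j\in\Z$ by $\Pi_0=1$ and $\Pi_j(x)\Pi_{j+1}(x)=R(j+x)$.
By induction and the identity $R(-1-t)=R(t)^{-1}$, we have for $j\ge0$
\begin{equation}\label{Pi}
\Pi_j(x)=\prod_{0<k<3j,\ 3\nmid k}(3x+k)^{(-1)^{j+k}},
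\qquad
\Pi_{-j}(x)=\Pi_j(-x)^{-1}.
\end{equation}
Proposition \ref{basic} (1) implies that
\begin{equation}\label{translate}
F_p(j+x)=F_p(x)^{(-1)^j}\,\Pi_j(x)\quad\text{in }\F_p(x)\text{ for all }j\in\Z.
\end{equation}

Let $\bar\jmath\in\{0,\dots,p-1\}$ be the residue of $j$ modulo $p$. We put $\eta_p(j)=-(-1)^{\bar\jmath}$ if $p/3<\bar\jmath<2p/3$, and $\eta_p(j)=0$ otherwise.
Then $\eta_p(-j)=-\eta_p(j)$, and
\begin{equation}\label{zeros}
p\mid A_p(j)\ \text{ if }\eta_p(j)=1,\qquad p\mid A_p(-j)\ \text{ if }\eta_p(j)=-1.
\end{equation}

\begin{lem}\label{valuations}
Let $n\ge3$ and $|j|\le n$.
\begin{enumerate}
\item $|\Pi_j(0)|\le n+1$, and $|\Pi_j(0)|_p\le3n$ for every odd prime $p$.
\item $|\ord_2\Pi_j(0)|=2|j|+O(\log n)$.
\item If $p>\sqrt{3n}$, then $\Pi_j(py)$ is $p^{\eta_p(j)}$ times a unit of $\Z_{(p)}[[y]]$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{Pi} it suffices to consider $j\ge0$, provided that we prove (1) for both $\Pi_j(0)$ and its inverse.
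The archimedean bound follows from $1\le R(i)^{-1}\le(i+2)/(i+1)$ for $i\ge0$.
The number $\Pi_j(0)$ is a $3$-adic unit, and $|\ord_2\Pi_j(0)|=\ord_2\bigl((3j)!/j!\bigr)$, which gives (2).

Let $q$ be a positive integer prime to $6$. In the sum
\[
\sum_{0<k<3j,\ 3\nmid k,\ q\mid k}(-1)^k=\sum_{0<l<3j/q,\ 3\nmid l}(-1)^l
\]
the terms $l=3i+1$ and $l=3i+2$ cancel. So the sum is $(-1)^{i+1}$ if $i+1/3<j/q<i+2/3$ for an integer $i$, and it is $0$ otherwise.
Letting $q$ run over the powers of $p$ not exceeding $3n$, we obtain the rest of (1).

If $p>\sqrt{3n}$, then only $q=p$ contributes, and $\ord_p\Pi_j(0)=\eta_p(j)$ because $j-ip\equiv j+i\pmod2$.
Moreover, each factor $3py+k$ is either a unit of $\Z_{(p)}[[y]]$ or $p$ times a unit. This proves (3).
\end{proof}

From now on we fix a number field $K$ and an element $\gamma\in K$, which plays the role of $2q_p$. For Wieferich primes, $K=\Q$ and $\gamma=0$.

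\begin{defn}
Let
\[
\varphi(x)=\frac{2+\gamma x}{2-\gamma x}=1+\gamma x+\frac{\gamma^2}2x^2+\cdots,
\qquad
\varphi_j(x)=\varphi(x)^{(-1)^j}\,\Pi_j(x)\in K[[x]].
\]
For $j\in\Z$ and $k\in\{0,1,2\}$, let $\lambda_{j,k}$ be the linear form on $K[t]^2$ that sends $(P,Q)$ to the coefficient of $x^k$ in
$P(j+x)-\varphi_j(x)Q(j+x)$.
\end{defn}

\begin{lem}\label{zero estimate}
The $6n+3$ forms $\lambda_{j,k}$ with $|j|\le n$ are linearly independent on the space of pairs of polynomials of degree at most $3n+2$.
\end{lem}
\begin{proof}
Let $Z\subset\pP^1_K$ be the divisor $3\sum_{|j|\le n}[j]$.
The forms define a surjection of sheaves $\sO_{\pP^1}^2\to\sO_Z$.
Every vector bundle on $\pP^1_K$ splits, so the kernel is $\sO(-\mu_1)\oplus\sO(-\mu_2)$ with $\mu_1\le\mu_2$ and $\mu_1+\mu_2=6n+3$.
It suffices to prove $\mu_1\ge3n$. Indeed, then $\mu_2\le3n+3$, and the twist of the kernel by $\sO(3n+2)$ has no $H^1$.

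Take a nonzero pair $(P,Q)$ of degree at most $\mu_1$ killed by all the forms, and put
\[
H(t)=(3t+2)P(t)P(t+1)-(3t+1)Q(t)Q(t+1).
\]
Since $\varphi_j(x)\varphi_{j+1}(x)=R(j+x)$, the polynomial $H$ vanishes to order at least $3$ at $-n,\dots,n-1$.
If $H=0$, then $P$ and $Q$ are both nonzero and $g=P/Q$ satisfies $g(t)g(t+1)=R(t)$.
This is impossible, because $\sum_{i\in\Z}(-1)^i\ord_{t=i-1/3}$ takes the value $0$ on $g(t)g(t+1)$ and the value $1$ on $R(t)$.
Hence $2\mu_1+1\ge\deg H\ge6n$, so $\mu_1\ge3n$.
\end{proof}

\begin{defn}
Evaluate these $6n+3$ forms on the $6n+6$ pairs $(t^a,0)$ and $(0,t^a)$ with $0\le a\le3n+2$.
By Lemma \ref{zero estimate}, the resulting matrix has a nonzero maximal minor. We fix one and call it $\Delta_n\in K^\times$.
We also put $V_n=\prod_{-n\le i<j\le n}(j-i)$.
\end{defn}

\section{Main result}
In this section we compare $\Delta_n$ with $V_n^{9/2}$ at every place of $K$ and apply the product formula.
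The integer $n$ is assumed to be large, and implied constants depend only on $K$ and $\gamma$.
The first estimate will be used at the archimedean places and at the small primes.

\begin{prop}\label{all places}
For every place $v$ of $K$, and uniformly in $v$,
\[
\log|\Delta_n|_v\le\frac92\log|V_n|_v+3\sum_{|j|\le n}\bigl(\log|\Pi_j(0)|_v\bigr)^++O(n\log n).
\]
\end{prop}
\begin{proof}
Embed $K$ in $\C$ or $\C_p$ according to $v$, and drop $v$ from the notation.
Put $\rho=\bigl(6n\max(1,|\gamma/2|)\bigr)^{-1}$, so that $\rho^{-1}=O(n)$ uniformly in $v$.
By \eqref{Pi}, each $\varphi_j$ with $|j|\le n$ is analytic on the disc $|x|\le\rho$ and satisfies $|\varphi_j(x)|=O(|\Pi_j(0)|)$ there.
Indeed, for $0<k<3n$, the number $|3x/k|$ is at most $1/(2n)$ in the archimedean case and less than $1$ in the non-archimedean case.

Let $I$ and $I'$ be the sets of exponents $a$ for which $(t^a,0)$ and $(0,t^a)$, respectively, occur in $\Delta_n$.
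Together they omit three exponents, so Lemma \ref{Schur} applies to both, and their cardinalities differ by at most $3$.
Introduce variables $x_{j,k}$ for $|j|\le n$ and $0\le k\le2$, and put $t_{j,k}=j+x_{j,k}$.
Let $D$ be the determinant whose row $(j,k)$ has the entries
\[
t_{j,k}^a\quad(a\in I),\qquad -\varphi_j(x_{j,k})\,t_{j,k}^a\quad(a\in I').
\]
Taking divided differences in each group of three rows, we see that
\[
D\Big/\prod_{j}\prod_{k<k'}(x_{j,k'}-x_{j,k})
\]
is analytic on the polydisc of radius $\rho$ and takes the value $\pm\Delta_n$ at the origin.

Choose radii $\rho_0<\rho_1<\rho_2\le\rho$ in the value group, with consecutive differences at least $\rho/4$.
By the maximum principle, it is enough to prove the asserted bound for $\log|D|$ when $|x_{j,k}|=\rho_k$ for all $j$ and $k$.
The $t_{j,k}$ then form a set $T$ of $6n+3$ points whose mutual distances lie between $\rho/4$ and $2n+1$.
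For $i\ne j$, the distance $|t_{i,k}-t_{j,k'}|$ equals $|i-j|$ in the non-archimedean case and is at most $(1+1/n)|i-j|$ in the archimedean case.
Thus $|V(T)|\le|V_n|^9e^{O(n)}$.

Expand $D$ along the columns indexed by $I$. There are at most $2^{6n+3}$ terms, indexed by partitions $T=S\sqcup S'$ with $\#S=\#I$.
By Lemma \ref{Schur}, each term has absolute value at most
\[
n^{O(n)}\,|V(S)V(S')|\prod_{|j|\le n}\max(1,|\Pi_j(0)|)^3.
\]
Lemma \ref{Cauchy} now gives the result.
\end{proof}

At the large primes the estimate involves two functions on $[0,\infty)$. The first measures denominators and the second measures additional divisibility:
\begin{align*}
\kappa(x)&=
\begin{cases}
\frac92+\frac x{12}&(x\le1),\\[2pt]
\frac92(2-x)^++3\bigl(\min(1,x-1)-\frac x3\bigr)^+&(x>1),
\end{cases}\\
w(x)&=\Bigl(3-\frac x6-3(2-x)^+\Bigr)^+.
\end{align*}
The graph of $w$ is a triangle over $[18/17,18]$ with apex $(2,8/3)$. We have
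\begin{equation}\label{integrals}
\int_0^\infty\kappa(x)\,dx=\frac92+\frac1{24}+\frac94+\frac34=\frac{181}{24},
\qquad
\int_0^\infty w(x)\,dx=\frac{384}{17}.
\end{equation}

Since $n$ is large, every prime $\p$ of $K$ above a prime $p>\sqrt{3n}$ is unramified, and $\gamma$ is $\p$-integral.
We call $\p$ \textit{special} if $\gamma\equiv2q_p\pmod\p$.

\begin{prop}\label{large primes}
Let $\p$ be a prime of $K$ above $p>\sqrt{3n}$, and put $\nu_\p=\ord_\p\Delta_n-\frac92\ord_\p V_n$.
\begin{enumerate}
\item $\nu_\p\ge-n\,\kappa(p/n)-O(1)$, and $\nu_\p\ge0$ if $p>3n$.
\item If $\p$ is special, then $\nu_\p\ge n\,w(p/n)-n\,\kappa(p/n)-O(1)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\sO\subset K$ be the valuation ring of $\p$, and let $L\subset\sO[t]^2$ be the module of pairs of degree at most $3n+2$.
Partition $\{-n,\dots,n\}$ into classes modulo $p$.
For a class $C$, let $c$ be its cardinality, let $\eta$ be the common value of $\eta_p$ on $C$, and choose $j_C\in C$. Define
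\[
\ell(C)=
\begin{cases}
\frac94c+\frac14|\eta|&\text{if }p\le n,\\[2pt]
\frac92&\text{if }p>n\text{ and }c=2,\\[2pt]
\frac32|\eta|&\text{if }p>n\text{ and }c=1,
\end{cases}
\qquad
b(C)=\frac94c(c-1)+\frac32\eta c-\ell(C).
\]
These cases are exhaustive, since $c\le2$ when $p>n$.
For a finitely generated $\sO$-module $\Lambda\subset K[t]^2$, let $e(C,\Lambda)$ be the least valuation of a determinant obtained by evaluating the $3c$ forms $\lambda_{j,k}$ with $j\in C$ on $3c$ elements of $\Lambda$.

\begin{cl}\label{claim1}
$e(C,L)\ge b(C)$ for every class $C$.
\end{cl}
\begin{proof}[Proof of Claim \ref{claim1}]
We use the basis of $\sO[t]^2$ consisting of the vectors $((t-j_C)^a,0)$, to which we assign the weight $a$, and the vectors $(0,(t-j_C)^a)$, to which we assign the weight $a+\eta$.
Substitute $x=py$ in the definition of $\lambda_{j,k}$.
By Lemma \ref{valuations} (3), for $j\in C$ the value of $\lambda_{j,k}$ on a basis vector of weight $\omega$ has valuation at least $\omega-k$.
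Hence a determinant formed from $3c$ distinct basis vectors has valuation at least the sum of their weights minus $3c$.

Suppose that $\alpha=3c/2-E$ of these vectors are of the first kind and $\beta=3c/2+E$ are of the second kind. The valuation is then at least
\[
\binom\alpha2+\binom\beta2+\eta\beta-3c=\frac94c(c-1)+\frac32\eta c-\frac94c+E^2+\eta E.
\]
We always have $E^2+\eta E\ge-|\eta|/4$. If $c=2$, then $E$ is an integer and $E^2+\eta E\ge0$.
This settles the first two cases.

Now let $p>n$ and $C=\{j\}$. Then $p-|j|>n\ge|j|$, so $|j|<p/2$, and the only index $k$ in \eqref{Pi} that can be divisible by $p$ is $k=p$.
Thus $\varphi_j=u\cdot(3x\pm p)^\eta$ for a unit $u$ of $\sO[[x]]$.
The coefficients of $1,x,x^2$ in
\begin{equation}\label{cleared}
(3x\pm p)^{\eta^-}P(j+x)-u\cdot(3x\pm p)^{\eta^+}Q(j+x)
\end{equation}
are integral linear forms on $L$.
They arise from the $\lambda_{j,k}$ by a triangular transformation of determinant $\pm p^{3\eta^-}$.
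Hence $e(C,L)\ge-3\eta^-=b(C)$.
\end{proof}

Next we add up the $b(C)$. Since $p^2>2n$, we have $\sum_Cc(c-1)/2=\ord_\p V_n$. Since $\eta_p$ is odd, $\sum_C\eta c=0$.
If $p\le n$, there are $p/3+O(1)$ classes with $\eta\ne0$.
If $p>n$, there are $(2n+1-p)^+$ classes with two elements, and the one-element classes with $\eta\ne0$ are the $\{j\}$ with $p/3<|j|\le\min(n,p-n-1)$.
In both cases,
\begin{equation}\label{sum of b}
\sum_Cb(C)=\frac92\ord_\p V_n-n\,\kappa(p/n)+O(1).
\end{equation}
Laplace expansion along the classes gives $\ord_\p\Delta_n\ge\sum_Cb(C)$.
If $p>3n$, then $\ord_\p V_n$ and all the $b(C)$ are zero. This proves (1).

We turn to (2). Put
\[
r=3n+3-\deg A_p-3(2n+1-p)^+,
\]
so that $r^+=n\,w(p/n)+O(1)$. By (1), we may assume that $p>n$ and $r>0$.
Let $G(t)=\prod(t-j_C)^3$, where $C$ runs over the two-element classes, and consider
\[
z_i=t^iG(t)\cdot\bigl(A_p(t),A_p(-t)\bigr)\in L\qquad(0\le i<r).
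\]
Their first components are monic of distinct degrees, so the $z_i$ form part of a basis of $L$.
Let $L'=L+\sum_i\sO\,p^{-1}z_i$.

\begin{cl}\label{claim2}
$e(C,L')\ge b(C)$ for every class $C$.
\end{cl}
\begin{proof}[Proof of Claim \ref{claim2}]
First let $C=\{j\}$. Since $\p$ is special, Proposition \ref{basic} (2) shows that $F_p(x)$ and the reduction of $\varphi(x)$ agree modulo $x^3$.
By \eqref{translate}, the following holds over $\sO/\p$:
\[
\frac{A_p(j+x)}{A_p(-j-x)}=u\cdot(3x)^\eta\cdot\bigl(1+O(x^3)\bigr).
\]
Therefore \eqref{cleared} vanishes modulo $(\p,x^3)$ for $(P,Q)=z_i$.
Its first three coefficients are thus integral on $L'$, and the argument of Claim \ref{claim1} applies unchanged.

Now let $c=2$. Modify the basis used in Claim \ref{claim1} by dividing by $p$ the vectors $((t-j_C)^a,0)$ with $a\ge3+\eta^+$ and the vectors $(0,(t-j_C)^a)$ with $a\ge3+\eta^-$, and lower their weights by one.
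Since $(t-j_C)^3$ divides $G$, it follows from \eqref{zeros} that $L'$ lies in the $\sO$-span of the modified basis.
For $\eta=0,1,-1$, the six smallest of the original weights are respectively
\[
(0,0,1,1,2,2),\qquad(0,1,1,2,2,3),\qquad(-1,0,0,1,1,2).
\]
In each case the largest of the six is $2+\eta^+$, while every lowered weight is still at least $2+\eta^+$.
So the sum of the six smallest weights remains $6+3\eta$, and $e(C,L')\ge3\eta=b(C)$.
\end{proof}

By Claim \ref{claim2} and Laplace expansion, the determinant of all the $6n+3$ forms on any $6n+3$ elements of $L'$ has valuation at least $\sum_Cb(C)$.
Complete the $z_i$ to a basis of $L$, which has rank $6n+6$.
By multilinearity, $\Delta_n$ is an $\sO$-linear combination of determinants on $6n+3$ distinct members of this basis.
Each such choice contains at least $r-3$ of the vectors $z_i\in pL'$. Hence
\[
\ord_\p\Delta_n\ge\sum_Cb(C)+r-3,
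\]
and (2) follows from \eqref{sum of b}.
\end{proof}

The local estimates combine into a weighted count of the primes in $W_f$. Put
\[
c_0=\frac{181}{24}+3\log2=9.6211\ldots.
\]

\begin{thm}\label{weighted}
If $f\in\Z[X]$ has degree $d\ge1$, then
\[
\sum_{p\in W_f}w(p/y)\log p\le\bigl(c_0d+o(1)\bigr)\,y\qquad(y\to\infty).
\]
\end{thm}
\begin{proof}
Up to finitely many primes, $W_f$ is the union of the sets attached to the nonconstant irreducible factors of $f$. So we may assume that $f$ is irreducible.
Since $w$ is Lipschitz and compactly supported, replacing $y$ by $n=\lfloor y\rfloor$ changes the sum by $O(1)$.

Let $\xi$ be a root of $f$, and take $K=\Q(\xi)$ and $\gamma=2\xi$.
For every large $p\in W_f$, there is a prime $\p$ above $p$ with $\xi\equiv q_p\pmod\p$.
This prime is special, and $d_\p\ge1/d$.
The product formula for $\Delta_n$ and $V_n$ gives
\begin{equation}\label{product}
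\sum_vd_v\Bigl(\log|\Delta_n|_v-\frac92\log|V_n|_v\Bigr)=0.
\end{equation}

We bound the left-hand side from above.
By Proposition \ref{all places} and Lemma \ref{valuations} (1), the archimedean places and the places above the odd primes $p\le\sqrt{3n}$ contribute at most $O(n^{3/2}\log n)$ in total.
Since $\Pi_{-j}(0)=\Pi_j(0)^{-1}$, Proposition \ref{all places} and Lemma \ref{valuations} (2) show that the places above $2$ contribute at most
\[
3\log2\sum_{j=1}^n2j+O(n\log n)=3n^2\log2+O(n\log n).
\]
By Proposition \ref{large primes}, the places above the primes $p>18n$ contribute at most $0$, and the remaining places contribute at most
\[
n\sum_p\kappa(p/n)\log p-\frac nd\sum_{p\in W_f}w(p/n)\log p+O(n).
\]
By \eqref{PNT} and \eqref{integrals}, the first term is $(181/24+o(1))n^2$.
Inserting these bounds in \eqref{product} and dividing by $n/d$ proves the theorem.
\end{proof}

\begin{thm}\label{main result}
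Let $f\in\Z[X]$ have degree $d\ge1$.
\begin{enumerate}
\item The upper logarithmic density of $W_f$ is at most $\frac{17}{384}c_0d<0.426\,d$.
\item If $d=1$, then the upper natural density of $W_f$ is at most $\frac{17}{197}\bigl(\frac{c_0}2+\frac{49}{24}\bigr)<0.592$.
\end{enumerate}
In particular, the non-Wieferich primes have lower logarithmic density greater than $4/7$ and lower natural density greater than $2/5$, and Conjecture $\mathrm{W}_2$ is true.
\end{thm}
\begin{proof}
(1) For $18\le p\le Y$, \eqref{integrals} gives
\[
\int_1^Yw(p/y)\,\frac{dy}{y^2}=\frac{384}{17\,p}.
\]
Integrating the inequality of Theorem \ref{weighted} against $dy/y^2$ over $[1,Y]$, we obtain
\[
\frac{384}{17}\sum_{p\in W_f,\ p\le Y}\frac{\log p}p\le\bigl(c_0d+o(1)\bigr)\log Y.
\]

(2) Write $\theta=\theta_{W_f}$ and $\delta=\limsup\theta(Y)/Y$. It suffices to bound $\delta$.
Let $g_1$ be the continuous function that equals $1$ on $[0,18/17]$, is linear on $[18/17,30/17]$ and vanishes beyond $30/17$.
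Let $g_2(x)=(x-6)/12$ on $[6,13]$, and $g_2=0$ elsewhere. Then
\[
1\le\tfrac12w(x)+g_1(x)+g_2(x)\qquad(0\le x\le13).
\]
Put $x=p/y$, multiply by $\log p$ and sum over the primes $p\in W_f$ with $p\le13y$.
By Theorem \ref{weighted}, the first term contributes at most $(c_0/2+o(1))y$.
By \eqref{PNT}, the third contributes at most $(49/24+o(1))y$.
The second contributes
\[
\frac{17}{12}\int_{18/17}^{30/17}\theta(xy)\,dx\le\Bigl(\frac{24}{17}\delta+o(1)\Bigr)y.
\]
Thus
\[
13\delta\le\frac{c_0}2+\frac{24}{17}\delta+\frac{49}{24},
\]
which is the required bound.

The last assertions follow from $0.426<3/7$, $0.592<3/5$ and $2\cdot0.426<1$.
\end{proof}

\section{Applications to the finite logarithm and to quadratic fields}
Both statements below depend on the constant in Theorem \ref{main result} (1) being smaller than $1/2$.

\begin{cor}\label{finite log}
The elements $1$, $\log_{\cA}(2)$ and $\log_{\cA}(2)^2$ of $\cA$ are linearly independent over $\Q$.
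More precisely, if $f\in\Z[X]$ is nonzero of degree at most $2$, then the primes with $f(q_p)\not\equiv0\pmod p$ have lower logarithmic density greater than $1/7$.
\end{cor}
\begin{proof}
The second assertion is trivial for constant $f$. Otherwise it follows from Theorem \ref{main result} (1), since $1-2\cdot0.426>1/7$.
A nontrivial linear relation would give, after clearing denominators, such an $f$ with $f(q_p)\equiv0\pmod p$ for all but finitely many $p$.
\end{proof}

\begin{cor}\label{quadratic fields}
Let $E$ be any quadratic field. The non-Wieferich primes that split in $E$ have lower logarithmic density greater than $1/14$, and so do the non-Wieferich primes that are inert in $E$.
\end{cor}
\begin{proof}
By Dirichlet's theorem, the split primes and the inert primes each have logarithmic density $1/2$.
Apply Theorem \ref{main result} (1) with $f=X$, and note that $1/2-0.426>1/14$.
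\end{proof}

\begin{rem}
Theorem \ref{main result} (1) is vacuous for $d\ge3$.
To reach Conjecture $\mathrm{W}_3$ with the same weight $w$, one would have to replace $c_0$ by a constant below $128/17=7.52\ldots$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Ba}
Bachmann, There are infinitely many non-Wolstenholme and non-Wieferich primes, arXiv:2612.09531.

\bibitem{La}
M.~Laurent, Sur quelques r\'esultats r\'ecents de transcendance, Ast\'erisque \textbf{198--200} (1991), 209--230.

\bibitem{Le}
E.~Lehmer, On congruences involving Bernoulli numbers and the quotients of Fermat and Wilson, Ann. of Math. (2) \textbf{39} (1938), 350--360.

\bibitem{Ma}
T.~Matsusaka, One of the numbers $Z_{\cA}(3)$ and $Z_{\cA}(5)$ is non-zero, arXiv:2611.36287.

\bibitem{MS}
T.~Matsusaka and S.~Seki, Some results on naive transcendence in the ring of integers modulo infinitely large primes, arXiv:2604.25566.

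\bibitem{Og}
Ogarko, More than one third of primes are non-Wieferich, arXiv:2612.36233.

\bibitem{Ru}
I.~Z.~Ruzsa, On congruence-preserving functions, Mat. Lapok \textbf{22} (1971), 125--134.

\bibitem{Si}
J.~H.~Silverman, Wieferich's criterion and the $abc$-conjecture, J. Number Theory \textbf{30} (1988), 226--237.

\bibitem{Tu}
Tuma, Quantitative avoidance of rational values by finite zeta residues: Pole cancellation, reflection and Schur complements in a determinant method, preprint (2026), doi:10.5281/zenodo.24615455.

\bibitem{Wi}
A.~Wieferich, Zum letzten Fermatschen Theorem, J. Reine Angew. Math. \textbf{136} (1909), 293--302.

\end{thebibliography}
\end{document}
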